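\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{comparison}{Comparison to the literature}
\setlist[enumerate]{label=\upshape(\arabic*)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}_+}
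\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[The sharp lower bound for minimal geodesics]{The sharp lower bound for the number\\ of minimal geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A geodesic of a closed Riemannian manifold is minimal if its lifts to the universal covering realise the distance between any two of their points. Ammann and L\"oh showed that first Betti number $b\geq4$ forces at least $(b+1)^2$ geometrically distinct minimal geodesics. We prove the lower bound $4b^2-3b$ and show that it is optimal for every~$b$. In particular, there are smooth metrics on tori of dimension at least~$3$ with only finitely many minimal geodesics, and on the $3$-torus the least possible number is~$27$. Along the way we prove the conjecture of Ammann and L\"oh that a centrally symmetric $b$-dimensional polytope has at least $2b(b-1)$ edges.
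\end{abstract}

\maketitle

\section{Introduction}

\subsection{The counting problem}

This article answers the following question; the terminology is fixed in Section~\ref{sec:prelim}.

\begin{question}\label{q:main}
What is the least number of geometrically distinct minimal geodesics on a closed connected Riemannian manifold with first Betti number~$b$?
\end{question}

Bangert found $b$ minimal geodesics for every metric~\cite{bangert}. On the $2$-torus there are infinitely many, by work of Hedlund~\cite{hedlund}. In dimension at least~$3$, Hedlund's construction and its variants~\cite{hedlund,bangert,ammann} keep all minimal geodesics near finitely many closed curves for most of the time, but this does not make their number finite.

The best previous bound is due to Ammann and L\"oh~\cite{AL}. Let $B\subset H_1(M;\R)$ be the unit ball of the stable norm. They showed that there are infinitely many minimal geodesics unless $B$ is a polytope, and at least $V(B)/2+E(B)$ if it is; here $V$ and $E$ count vertices and edges. This gives the bound $2b^2-b$ for $b\leq3$ and $(b+1)^2$ for $b\geq4$. They announced a slightly better edge count and conjectured $E(B)\geq2b(b-1)$, which would give $2b^2-b$ for all~$b$ \cite[Theorem~1.3, Remark~1.4]{AL}. They also asked whether the number can be finite when $b\geq2$, and they expected the least number on the $3$-torus to lie between $15$ and $27$ \cite[Open Question~1.9, Section~9.5]{AL}.

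\subsection{The sharp bound}

A geodesic is \emph{$\R$-homologically minimal} if it is already minimizing on the maximal free abelian covering. Such geodesics are minimal, and the two notions agree if $\pi_1(M)$ is free abelian.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold and let $b:=\dim_\R H_1(M;\R)$.
\begin{enumerate}
\item\label{main:lower} Every Riemannian metric on $M$ has at least $4b^2-3b$ geometrically distinct $\R$-homologically minimal geodesics.
\item\label{main:sharp} If $\dim M\geq3$, then some smooth Riemannian metric on $M$ has exactly $4b^2-3b$ geometrically distinct $\R$-homologically minimal geodesics.
\end{enumerate}
\end{theorem}

Applying the second part to $T^b\times S^3$, we see that the answer to Question~\ref{q:main} is $4b^2-3b$ for every~$b$. For tori we obtain:

\begin{corollary}
Let $n\geq3$. The least number of geometrically distinct minimal geodesics of a Riemannian metric on $T^n$ is $4n^2-3n$. For $T^3$ it is~$27$.
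\end{corollary}

We sketch the proof of the lower bound. Suppose that the number is finite. Then $B$ is a polytope, each vertex yields a closed geodesic, and each edge yields the geodesics of Ammann and L\"oh. The new point is that a vertex $x$ also yields non-closed geodesics, which travel in direction~$x$ and make sideways steps. By finiteness, these steps must generate all edge directions at~$x$ at optimal cost. One step might serve several edges, so we cannot simply count edges. What we obtain is a lower bound by the nonnegative rank $\rk(x^*)$ of the facet $x^*$ of the dual ball (Definition~\ref{def:rank}). The proof is then completed by the following inequality.

\begin{theorem}\label{thm:polytope}
Let $b\geq2$ and let $B\subset\R^b$ be a centrally symmetric polytope with non-empty interior. Then
\[ 2\cdot E(B)\;\geq\sum_{x\text{ vertex of }B}\rk(x^*)\;\geq\;4b(b-1). \]
In particular, the cross-polytope minimizes the number of edges.
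\end{theorem}

This proves the conjecture mentioned above. For simplicial polytopes, the edge estimate is contained in work of Stanley~\cite{stanley}.

\subsection{A refinement}

The proof distinguishes three kinds of geodesics.

\begin{theorem}[refinement of Theorem~\ref{thm:main}]\label{thm:refined}
Let $M$ be a closed connected Riemannian manifold with first Betti number $b\geq2$ that has only finitely many geometrically distinct $\R$-homologically minimal geodesics. Then the stable norm unit ball $B$ is a polytope, and among these geodesics there are
\begin{enumerate}
\item at least $V(B)/2\geq b$ closed ones,
\item at least $\frac12\sum_x\rk(x^*)\geq2b(b-1)$ non-closed homologically homoclinic ones,
\item and at least $E(B)\geq2b(b-1)$ further ones.
\end{enumerate}
If the total number is $4b^2-3b$, then $B$ is a cross-polytope, all these bounds are attained, and the geodesics of the third kind are homologically heteroclinic.
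\end{theorem}

\subsection{Discussion of sharpness}

The metrics in Theorem~\ref{thm:main}~\ref{main:sharp} are of Hedlund type, with two additional features. A sideways step costs exactly its stable norm, and two consecutive steps become cheaper when they are moved apart. Hence no minimal geodesic makes two steps. Some fine tuning of this kind is unavoidable:

\begin{proposition}\label{prop:unstable}
On a closed connected manifold with first Betti number at least~$2$, the metrics with infinitely many geometrically distinct $\R$-homologically minimal geodesics are dense in the $C^\infty$-topology.
\end{proposition}

\subsection{Open problems}

If $\pi_1(M)$ is not free abelian, then our examples may have further minimal geodesics, which are not $\R$-homologically minimal. We do not determine the least number of minimal geodesics on such manifolds. We also do not know whether real analytic metrics can attain the bound when $b\geq2$.

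\subsection*{Organisation of this paper}

Section~\ref{sec:prelim} introduces the tools. In Section~\ref{sec:new} we attach minimal geodesics to edges and vertices. Theorem~\ref{thm:polytope} is proved in Section~\ref{sec:polytopes}, and the lower bounds and Proposition~\ref{prop:unstable} in Section~\ref{sec:proofs}. The examples are constructed in Section~\ref{sec:examples}, which depends only on Section~\ref{sec:prelim}.

\section{Minimal geodesics, calibrations, and polytopes}\label{sec:prelim}

\subsection{Conventions}

Geodesics have unit speed. Two geodesics $\R\to M$ are \emph{geometrically distinct} if they do not differ by a time shift and possibly a time reversal. For $b=0$, Theorem~\ref{thm:main} is trivial. We therefore work in the following situation.

\begin{setup}\label{setup}
Let $M$ be a closed connected Riemannian manifold, let $H:=H_1(M;\R)$, and let $b:=\dim H\geq1$. Let $\Lambda\subset H$ be the lattice of integral classes. Let $X\to M$ be the Riemannian covering associated with $\pi_1(M)\to\Lambda$. We write $d$ for its distance function and $p\mapsto p+z$ for the deck action of $z\in\Lambda$. Let $J\colon X\to H$ be a Jacobi map; it is smooth and satisfies $J(p+z)=J(p)+z$. The stable norm $\|\cdot\|$ is the norm on $H$ with
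\[ \|z\|=\lim_{k\to\infty}\frac{d(p,p+kz)}k\leq d(p,p+z)\qquad(z\in\Lambda,\ p\in X). \]
Its unit ball is $B$, and $B^*\subset H^*$ is the dual unit ball.
\end{setup}

We use the following theorem of D.~Burago~\cite{burago}, in the form proved by Ammann and L\"oh \cite[Proposition~4.7(3)]{AL}.

\begin{theorem}\label{thm:burago}
There is a constant $C_0$ such that $\bigl|d(p,q)-\|J(q)-J(p)\|\bigr|\leq C_0$ for all $p,q\in X$.
\end{theorem}

A \emph{curve} in $X$ is a $1$-Lipschitz map from an interval to~$X$. A \emph{segment} is an isometric embedding of a compact interval, and a \emph{line} is an isometric embedding of~$\R$. The $\R$-homologically minimal geodesics are the projections of lines. Two lines are \emph{equivalent} if they differ by a time shift and a deck transformation. No line is equivalent to its reversal, as this would force a zero of the velocity. So if $\cN$ is the number of geometrically distinct $\R$-homologically minimal geodesics, there are $2\cN$ equivalence classes of lines.

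The \emph{terminal} and \emph{initial asymptotes} of a line $\gamma$ are the accumulation points of $J(\gamma(t))/t$ for $t\to+\infty$ and $t\to-\infty$, respectively. They lie in~$B$. Suppose that both are unique. Then $\gamma$ is \emph{homologically homoclinic} if they agree, and \emph{homologically heteroclinic} otherwise.

A \emph{forward limit} of $\gamma$ is a locally uniform limit of lines $\gamma(t_k+\cdot)-z_k$ with $t_k\to+\infty$ and $z_k\in\Lambda$. Forward limits exist, they are lines, and their own forward limits are forward limits of~$\gamma$. \emph{Backward limits} are defined with $t_k\to-\infty$ and have the analogous properties.

\subsection{Calibrations}

\begin{definition}[calibration, defect]
A \emph{calibration} of class $\omega\in B^*$ is a $1$-Lipschitz function $u\colon X\to\R$ with $u(p+z)=u(p)+\omega(z)$ for all $p\in X$ and $z\in\Lambda$. The \emph{defect} of a curve $\sigma\colon[s,t]\to X$ is
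\[ D_u(\sigma):=t-s-u(\sigma(t))+u(\sigma(s))\geq0. \]
On an unbounded interval, $D_u(\sigma)$ is the supremum over all compact subintervals. We say that $u$ \emph{calibrates} $\sigma$ if $D_u(\sigma)=0$. For $p,q\in X$ we put
\[ \delta_u(p,q):=d(p,q)-u(q)+u(p)\geq0. \]
\end{definition}

Every $\omega\in B^*$ has a calibration. Indeed, fix $o\in X$ and take $u(p):=\inf_{z\in\Lambda}\bigl(d(o+z,p)+\omega(z)\bigr)$, which is at least $-d(o,p)$.

The defect is additive under concatenation, invariant under~$\Lambda$, and affine in~$u$. A calibrated curve defined on $\R$ is a line. If a line has finite defect, then its forward and backward limits are calibrated. The function $\delta_u$ is $\Lambda$-invariant, satisfies the triangle inequality, and is $2$-Lipschitz in each variable. The defect of a curve from $p$ to $q$ is at least $\delta_u(p,q)$, with equality for segments. As $u-\omega\circ J$ is periodic,
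\begin{equation}\label{eq:defect}
D_u(\sigma|_{[s,t]})=t-s-\omega\bigl(J(\sigma(t))-J(\sigma(s))\bigr)+O(1),
\end{equation}
with an error bound that depends only on~$u$.

\subsection{Axes and barriers}

An \emph{axis} is a line $A$ with $A(t+\ell)=A(t)+z$ for some $\ell>0$, some $z\in\Lambda$, and all~$t$. We identify axes that differ by a time shift. We have $\|z\|=\ell$, and we call $z$ a \emph{period} and $z/\ell\in\partial B$ the \emph{direction} of~$A$. A calibration of class $\omega$ calibrates $A$ if $\omega(z/\ell)=1$; otherwise $A$ has infinite defect. Finitely many axes with the same direction have a common period.

If $u$ calibrates the axes $A$ and $A'$, we define the \emph{barrier}
\[ \Delta_u(A,A'):=\inf\bigl\{\delta_u(p,q)\bigm|p\in A,\ q\in A'\bigr\}. \]

\begin{lemma}\label{lem:barrier}
Let $u$ calibrate the axes $A$, $A'$, and $A''$.
\begin{enumerate}
\item\label{bar:limit} We have $\delta_u(A(s),A'(t))\to\Delta_u(A,A')$ for $s\to-\infty$ and $t\to+\infty$.
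\item\label{bar:triangle} If $A$ and $A'$ have the same direction, then
\[ \Delta_u(A,A'')\leq\Delta_u(A,A')+\Delta_u(A',A''). \]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\delta_u(p,p')=0$ whenever $p$ precedes $p'$ on a calibrated axis.

Ad~\ref{bar:limit}: By the triangle inequality, $\delta_u(A(s),A'(t))$ does not increase when $s$ decreases or $t$ increases.

Ad~\ref{bar:triangle}: Let $p\in A$, $q,p'\in A'$, and $q'\in A''$. Translating $p$ and $q$ backwards by a large common period of $A$ and $A'$, we may assume that $q$ precedes~$p'$. Then $\delta_u(p,q')\leq\delta_u(p,q)+\delta_u(p',q')$.
\end{proof}

\begin{comparison}
Calibrations and barriers are standard tools of Aubry--Mather and weak KAM theory; $\Delta_u$ is a version of Mather's Peierls barrier~\cite{mather}. Barriers were used to find connecting orbits by Fathi~\cite{fathi} and by Contreras and Paternain~\cite{CP}.
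\end{comparison}

\subsection{Dual faces and nonnegative rank}

Suppose that $B$ is a polytope and $b\geq2$. A face $F$ of $B$ has the dual face $F^*:=\{\omega\in B^*\mid\omega|_F=1\}$. For a vertex $x$, the face $x^*$ is a facet of~$B^*$. The facets of $x^*$ are given by the inequalities $1-\omega(y)\geq0$, where $y$ runs through the neighbours of~$x$.

\begin{definition}[nonnegative rank]\label{def:rank}
Let $K$ be a polytope of positive dimension. Then $\rk(K)$ is the least number $a$ of functions $g_1,\dots,g_a\colon K\to\R_{\geq0}$, not necessarily affine, such that every affine function $K\to\R_{\geq0}$ is a nonnegative linear combination of them.
\end{definition}

\begin{remark}\label{rem:rank}
By Farkas' lemma, it suffices to represent the affine functions that define the facets of~$K$. Thus $\rk(K)$ lies between $\dim K+1$ and the number of facets. It also suffices to find the $g_\alpha$ and the representations on the vertex set: one then extends the $g_\alpha$ to $K$ by writing each point, in one chosen way, as a convex combination of vertices. So $\rk(K)$ is the nonnegative rank of the slack matrix, which Yannakakis identified with the extension complexity~\cite{yannakakis}.
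\end{remark}

\section{Finding minimal geodesics at edges and vertices}\label{sec:new}

Throughout this section we assume Setup~\ref{setup} and that $\cN$ is finite.

\subsection{The face that carries a line}

\begin{lemma}\label{lem:limitaxis}
Every line has an axis as a forward limit and an axis as a backward limit.
\end{lemma}

\begin{proof}
The unit vectors of $M$ tangent to projections of lines form a compact invariant set of the geodesic flow, consisting of finitely many orbits. The forward (or backward) limit set of the given orbit contains a minimal compact invariant set~$\Sigma$. By Baire's theorem, some compact orbit arc has non-empty interior in~$\Sigma$. By minimality, the orbit of an interior point returns to this arc at arbitrarily large times. Hence it is periodic, and it lifts to an axis.
\end{proof}

\begin{lemma}\label{lem:polytope}
The ball $B$ is a polytope, and each vertex is the direction of an axis.
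\end{lemma}

\begin{proof}
Let $u$ be a calibration of class $\omega\in\partial B^*$. Choose $y\in\partial B$ with $\omega(y)=1$, and choose $z_k\in\Lambda$ such that $z_k-ky$ is bounded. By Theorem~\ref{thm:burago}, segments from $o$ to $o+z_k$ have length $k+O(1)$ and bounded defect. After we centre and translate them, a subsequence converges to a line of finite defect. By Lemma~\ref{lem:limitaxis}, there is a calibrated axis. So the finite set of directions of axes meets every supporting hyperplane of~$B$, and $B$ is its convex hull.
\end{proof}

From now on let $b\geq2$. For a line $\gamma$, let $\Omega(\gamma)$ be the set of all $\omega\in B^*$ for whose calibrations $\gamma$ has finite defect. By~\eqref{eq:defect}, the choice of calibration does not matter. Defects are nonnegative and affine in the calibration. Thus a proper convex combination of two points of $B^*$ lies in $\Omega(\gamma)$ if and only if both points do. So $\Omega(\gamma)$ is a face of~$B^*$, and it does not contain~$0$.

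\begin{definition}
The line $\gamma$ is \emph{carried} by the face $F$ of $B$ if $\Omega(\gamma)=F^*$.
\end{definition}

Lines carried by different faces are inequivalent. An axis whose direction is a vertex $x$ is carried by~$x$. As $x^*$ spans $H^*$, Equation~\eqref{eq:defect} shows that
\begin{equation}\label{eq:straight}
J(\gamma(t))=t\cdot x+O(1)\quad\text{for every line $\gamma$ carried by a vertex $x$.}
\end{equation}
In particular, such lines are homologically homoclinic.

\subsection{Lines carried by edges}

The construction in this subsection is that of Ammann and L\"oh \cite[Section~6]{AL}. We include it in order to identify the carrying face.

\begin{proposition}\label{prop:edge}
Every edge $e=[x,y]$ of $B$ carries at least two classes of lines. If it carries exactly two, then both are homologically heteroclinic.
\end{proposition}

\begin{proof}
Let $u$ be a calibration whose class $\omega$ lies in the relative interior of~$e^*$. Call $w\in(x,y)$ \emph{admissible} if $w=z/\|z\|$ for some $z\in\Lambda$ and $w$ is not the direction of an axis. By Lemma~\ref{lem:polytope}, admissible points are dense in~$e$. For such a point choose $\eta\in H^*$ with $\eta(x)<0=\eta(w)<\eta(y)$.

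Let $p_k$ minimize $d(p,p+kz)$ over $p\in X$, and let $\ell_k$ be the minimum. The translates of a segment from $p_k$ to $p_k+kz$ form a curve $\sigma_k$ with $\sigma_k(t+\ell_k)=\sigma_k(t)+kz$. Each subarc of length $\ell_k$ is a segment, by the choice of~$p_k$, and its defect is $\ell_k-k\|z\|\leq C_0$. The function $\eta\circ J\circ\sigma_k$ is periodic. We shift a minimum to $t=0$, translate $\sigma_k(0)$ into a fixed compact set, and pass to a limit. This gives a line $\gamma_w^+$ of finite defect along which $\eta\circ J$ is bounded below. Using maxima instead, we get a line $\gamma_w^-$ of finite defect along which $\eta\circ J$ is bounded above.

As $\omega\in\Omega(\gamma_w^\pm)$, these lines are carried by $e$, $x$, or~$y$. The vertices are excluded by~\eqref{eq:straight}. By~\eqref{eq:defect}, all their asymptotes lie in~$e$. The terminal asymptotes of $\gamma_w^+$ lie in $[w,y]$ and the initial ones in $[x,w]$; for $\gamma_w^-$ the roles are exchanged.

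Suppose that $\gamma_w^+$ is equivalent to $\gamma_{w'}^-$. Comparing asymptotes gives $w=w'$. Then $\eta\circ J$ is bounded along this line, and an axis obtained from Lemma~\ref{lem:limitaxis} has direction~$w$. This contradicts admissibility. So $e$ carries at least two classes.

If there are only two, then all $\gamma_w^+$ lie in one class and all $\gamma_w^-$ in the other. Letting $w$ tend to $x$ and to $y$, we see that $\gamma_w^+$ has the unique initial asymptote $x$ and the unique terminal asymptote~$y$. The same argument applies to $\gamma_w^-$.
\end{proof}

\subsection{Lines carried by vertices}

Fix a vertex $x$ of~$B$. Let $\omega_1,\dots,\omega_m$ be the vertices of~$x^*$, and let $u_1,\dots,u_m$ be any calibrations of these classes. Let $\gamma_1,\dots,\gamma_a$ represent the classes of those lines carried by $x$ that are not axes.

\begin{proposition}\label{prop:vertex}
For each neighbour $y$ of $x$ there are $\lambda_1,\dots,\lambda_a\geq0$ with
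\[ 1-\omega_i(y)=\sum_{\alpha=1}^a\lambda_\alpha\cdot D_{u_i}(\gamma_\alpha)\qquad\text{for all }i\in\{1,\dots,m\}. \]
In particular, $a\geq\rk(x^*)$.
\end{proposition}

Let $u$ be the average of the~$u_i$. We abbreviate $D:=D_u$ and $\Delta:=\Delta_u$. The axes calibrated by $u$ are those with direction~$x$; we call them \emph{$x$-axes}. They form finitely many $\Lambda$-orbits. Thus they have a common period~$z_0$, and every compact set meets only finitely many of them. By Lemma~\ref{lem:barrier}~\ref{bar:limit}, $\Delta$ is the average of the~$\Delta_{u_i}$.

\begin{lemma}\label{lem:proper}
Let $A$ be an $x$-axis and let $R>0$. All curves $\sigma$ that start on $A$ and have $D(\sigma)\leq R$ stay within a fixed distance of~$A$. Only finitely many $x$-axes come within a given distance of~$A$. Consequently, $\Delta$ takes only finitely many values below~$R$ on pairs of $x$-axes.
\end{lemma}

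\begin{proof}
We have $D_{u_i}(\sigma)\leq mR$ for all~$i$, and the $\omega_i$ span~$H^*$. By~\eqref{eq:defect}, the vector $J(\sigma(t))-J(\sigma(s))-(t-s)x$ is therefore uniformly bounded. Theorem~\ref{thm:burago} gives the first claim. An $x$-axis that comes within a given distance of $A$ meets a fixed compact set, because both axes are invariant under~$z_0$. This gives the second claim. The last one follows since $\Delta$ is $\Lambda$-invariant and there are finitely many orbits.
\end{proof}

A pair $(A,A')$ of $x$-axes is \emph{irreducible} if $\Delta(A,A')>0$ and there is no $x$-axis $A''$ for which $\Delta(A,A')=\Delta(A,A'')+\Delta(A'',A')$ with both summands positive.

\begin{lemma}\label{lem:irreducible}
If $(A,A')$ is irreducible, then there is an $\alpha\in\{1,\dots,a\}$ such that $D_{u_i}(\gamma_\alpha)=\Delta_{u_i}(A,A')$ for all~$i$.
\end{lemma}

\begin{proof}
Let $\Delta_0:=\Delta(A,A')$. Let $\sigma_k\colon\R\to X$ follow $A$ up to $A(-k)$, then a segment to $A'(k)$, and then~$A'$. By Lemma~\ref{lem:barrier}, we have $D_{u_i}(\sigma_k)\to\Delta_{u_i}(A,A')$ and $D(\sigma_k)\to\Delta_0$. Replacing a piece of $\sigma_k$ by a segment cannot lower the defect below~$\Delta_0$. Hence
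\[ 0\leq t-s-d\bigl(\sigma_k(s),\sigma_k(t)\bigr)\leq D(\sigma_k)-\Delta_0\qquad\text{for all }s<t. \]
We shift time so that $\sigma_k|_{(-\infty,0]}$ has half of the defect $D(\sigma_k)$. By Lemma~\ref{lem:proper}, we can translate by multiples of $z_0$ so that the points $\sigma_k(0)$ lie in a compact set. A subsequence then converges to a line $\gamma$ that stays within bounded distance of~$A$ and satisfies
\begin{equation}\label{eq:semicont}
D_{u_i}(\gamma)\leq\Delta_{u_i}(A,A')\qquad\text{for all }i.
\end{equation}

The axes that occur as limits of $\gamma$ are calibrated by~$u$, so they are $x$-axes. By Lemmas~\ref{lem:limitaxis} and~\ref{lem:proper}, there are $x$-axes $A_\pm$ and times $s_\nu\to-\infty$, $t_\nu\to+\infty$ with $d(\gamma(s_\nu),A_-)\to0$ and $d(\gamma(t_\nu),A_+)\to0$. We put
\[ r_-:=\tfrac12\Delta_0-D(\gamma|_{(-\infty,0]})\quad\text{and}\quad r_+:=\tfrac12\Delta_0-D(\gamma|_{[0,\infty)}). \]
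We cut $\sigma_k$ at $s_\nu$ and $t_\nu$, and let first $k$ and then $\nu$ tend to infinity. The defects of the three pieces tend to $r_-$, $D(\gamma)$, and~$r_+$. Therefore
\[ \Delta(A,A_-)\leq r_-,\qquad\Delta(A_-,A_+)\leq D(\gamma),\qquad\Delta(A_+,A')\leq r_+. \]
The right-hand sides add up to~$\Delta_0$. By the triangle inequality, all three estimates are equalities, and $\Delta(A_-,A')=\Delta_0-r_-\geq\Delta_0/2>0$. Irreducibility gives $r_-=0$. In the same way $r_+=0$.

Thus $D(\gamma)=\Delta_0$. So the average of the inequalities~\eqref{eq:semicont} is an equality, and hence so is each of them. The line $\gamma$ is carried by~$x$. It is not an axis, because $0<D(\gamma)<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vertex}]
Let $\mathcal C\subset\R^m$ be the convex cone generated by the vectors $(D_{u_i}(\gamma_\alpha))_i$ for $\alpha\in\{1,\dots,a\}$. It is closed.

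We first show that $(\Delta_{u_i}(A,A'))_i\in\mathcal C$ for all $x$-axes $A$ and~$A'$. By Lemma~\ref{lem:proper}, we may argue by induction on the value $\Delta(A,A')$. If it is zero, the vector is zero. Irreducible pairs are covered by Lemma~\ref{lem:irreducible}. In the remaining case we have $\Delta(A,A')=\Delta(A,A'')+\Delta(A'',A')$ with smaller summands. Each $\Delta_{u_i}$ satisfies the triangle inequality and their average is~$\Delta$. So the same equality holds for each $\Delta_{u_i}$, and the induction hypothesis applies.

Now let $y$ be a neighbour of~$x$. By Lemma~\ref{lem:polytope}, some $z\in\Lambda$ is a positive multiple of~$y$. As $[x,y]\subset\partial B$, we have $\|kz+\nu z_0\|=k\|z\|+\nu\|z_0\|$ for $k,\nu\in\N$. Let $A$ be an $x$-axis and $p\in A$. Lemma~\ref{lem:barrier} and Theorem~\ref{thm:burago} give
\[ \Delta_{u_i}(A,A+kz)=\lim_{\nu\to\infty}\delta_{u_i}(p-\nu z_0,p+kz+\nu z_0)=k\|z\|\cdot\bigl(1-\omega_i(y)\bigr)+O(1), \]
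uniformly in~$k$. Dividing by $k\|z\|$ and letting $k\to\infty$, we obtain $(1-\omega_i(y))_i\in\mathcal C$. The estimate $a\geq\rk(x^*)$ follows from Remark~\ref{rem:rank}.
\end{proof}

\section{Edges and nonnegative ranks of centrally symmetric polytopes}\label{sec:polytopes}

We first show that a large symmetric section forces a large nonnegative rank.

\begin{lemma}\label{lem:section}
Let $K\subset\R^n$ be a polytope of dimension $n\geq1$ and let $L\subset\R^n$ be a linear subspace. Let $\cL=-\cL$ be a finite set of linear forms, each at most~$1$ on~$K$, such that
\[ K\cap L=\{v\in L\mid l(v)\leq1\text{ for all }l\in\cL\}. \]
Then $\rk(K)\geq n+\dim L$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_a$ be as in Definition~\ref{def:rank}. For $\lambda\in\R^a$ put $g_\lambda:=\sum_\alpha\lambda_\alpha g_\alpha$. Let $Z\subset\R^a$ be the subspace of all $\lambda$ for which $g_\lambda$ is affine, and let $k$ be its codimension. Let $\pi\colon Z\to(\R^n)^*$ send $\lambda$ to the linear part of~$g_\lambda$. This map is surjective, so
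\[ a=k+n+\dim\ker\pi. \]
It remains to show that $\dim\ker\pi\geq\dim L-k$.

For $l\in\cL$ choose $f_l\in\R_{\geq0}^a$ with $g_{f_l}=1-l$. The polytope $Q:=K\cap L$ is centrally symmetric and has dimension $\dim L$. For a face $F$ of $Q$, including $Q$ itself, let
\[ I(F):=\{\alpha\mid g_\alpha\text{ vanishes on }F\}\quad\text{and}\quad W(F):=I(F)\cup I(-F). \]
We claim: \emph{if $\dim F>k$, then there are a facet $F'$ of $F$ and a vector in $\ker\pi$ whose support is contained in $W(F')$ but not in $W(F)$.}

Let $T$ be the linear space parallel to $F$ and $-F$. Let $Z_F$ consist of the vectors in $Z$ with support in $W(F)$. We split $\lambda\in Z_F$ as $\lambda'+\lambda''$, where $\lambda'$ keeps the coordinates in $I(F)$. The condition $\lambda'\in Z$ defines a subspace of codimension at most $k$ in~$Z_F$. On this subspace, $g_{\lambda'}$ and $g_{\lambda''}$ are affine and vanish on $F$ and $-F$, respectively; thus $\pi(\lambda)|_T=0$. Hence
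\[ S:=\{\pi(\lambda)|_T\mid\lambda\in Z_F\}\subset T^* \]
has dimension at most $k<\dim T$.

The forms $l\in\cL$ that define facets of $F$ span~$T^*$, as $F$ is bounded. So there is an $l\in\cL$ with $l|_T\notin S$ for which $F':=F\cap\{l=1\}$ is a facet of~$F$. The vector $f_l+f_{-l}$ lies in $\ker\pi$. Its support is not contained in $W(F)$, because $f_l\notin Z_F$ and $f_{-l}\geq0$. On the other hand, $1-l$ vanishes on $F'$ and $1+l$ vanishes on~$-F'$. By nonnegativity, $f_l$ is supported in $I(F')$ and $f_{-l}$ in $I(-F')$. This proves the claim.

If $\dim L>k$, we apply the claim $\dim L-k$ times, starting with $F=Q$. The sets $W(F)$ increase along the resulting chain of faces. So the vectors that we obtain in $\ker\pi$ are linearly independent.
\end{proof}

\begin{remark}
Taking $L=\R^n$, we see that every centrally symmetric $n$-polytope has extension complexity at least~$2n$. For cubes this is due to Fiorini, Kaibel, Pashkovich, and Theis \cite[Proposition~5.9]{FKPT}. Grande, Padrol, and Sanyal gave a proof for cubes that uses pairs of disjoint facets~\cite{GPS}.
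\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
The number of facets of $x^*$ is the degree of~$x$. So the first inequality follows from Remark~\ref{rem:rank}.

For the second one we use Auerbach's classical choice of basis. Let $x_1,\dots,x_b$ be vertices of $B$ for which $|\det(x_1,\dots,x_b)|$ is maximal. By Cramer's rule, the dual basis $\xi_1,\dots,\xi_b$ lies in~$B^*$. Let $\pm y_1,\dots,\pm y_r$ be the vertices other than $\pm x_1,\dots,\pm x_b$.

Fix~$i$. The polytope $K:=x_i^*-\xi_i$ is full-dimensional in the space $\{\eta\mid\eta(x_i)=0\}$, which has dimension $b-1$. It is given there by
\[ |\eta(x_j)|\leq1\quad(j\neq i)\qquad\text{and}\qquad|\xi_i(y_\nu)+\eta(y_\nu)|\leq1\quad(1\leq\nu\leq r). \]
Let $L$ be the subspace on which all $\eta(y_\nu)$ vanish. Then $\dim L\geq b-1-r$, and on $L$ the second group of inequalities holds automatically. Lemma~\ref{lem:section}, applied to the forms $\eta\mapsto\pm\eta(x_j)$ with $j\neq i$, gives
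\[ \rk(x_i^*)\geq2(b-1)-r. \]
The same holds for $-x_i$. For the other $2r$ vertices we use $\rk(x^*)\geq\dim x^*+1=b$. In total,
\[ \sum_x\rk(x^*)\geq2b\cdot\bigl(2(b-1)-r\bigr)+2r\cdot b=4b(b-1).\qedhere \]
\end{proof}

\section{Proofs of the lower bounds}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}~\ref{main:lower} and Theorem~\ref{thm:refined}}

We may assume that $\cN$ is finite. For $b=1$, Lemma~\ref{lem:polytope} gives $\cN\geq1$. Let $b\geq2$. Then $B$ is a polytope. Each vertex $x$ carries at least one class of axes (Lemma~\ref{lem:polytope}) and at least $\rk(x^*)$ other classes (Proposition~\ref{prop:vertex}). The latter are homologically homoclinic by~\eqref{eq:straight}. Each edge carries at least two classes (Proposition~\ref{prop:edge}). Reversing a line replaces its carrying face $F$ by~$-F$. Thus we obtain the three families of Theorem~\ref{thm:refined}, and Theorem~\ref{thm:polytope} gives
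\begin{equation}\label{eq:count}
2\cN\geq V(B)+\sum_x\rk(x^*)+2E(B)\geq2b+8b(b-1).
\end{equation}
Hence $\cN\geq4b^2-3b$.

If equality holds, then all the estimates are equalities. In particular $V(B)=2b$, so $B$ is a cross-polytope. Moreover, each edge carries exactly two classes, and these are homologically heteroclinic by Proposition~\ref{prop:edge}.\qed

\subsection{Proof of Proposition~\ref{prop:unstable}}

Let $g$ be a metric for which $\cN$ is finite. Let $f\colon M\to\R_{\geq0}$ be smooth and vanish exactly on the projections of the axes. We show that $g':=(1+f)g$ has infinitely many classes of lines. This suffices, since $f$ can be arbitrarily small.

The stable norm of $g'$ is at least that of~$g$. The two norms agree at the vertices of $B$ by Lemma~\ref{lem:polytope}, so they are equal. Calibrations for $g$ are also calibrations for~$g'$.

Suppose that $g'$ has finitely many classes of lines. We apply Proposition~\ref{prop:vertex} to~$g'$, with calibrations $u_i$ for~$g$. Some $\lambda_\alpha$ is positive, and $\omega_i(y)=1$ for some~$i$. So $u_i$ calibrates a $g'$-line $\gamma_\alpha$ that is not an axis. As $u_i$ is $1$-Lipschitz for~$g$, the function $f$ vanishes along $\gamma_\alpha$, and $\gamma_\alpha$ is also a $g$-line. Its projection lies in a finite union of closed geodesics and hence coincides with one of them. This is a contradiction.\qed

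\section{Examples that attain the bound}\label{sec:examples}

We prove Theorem~\ref{thm:main}~\ref{main:sharp}. Let $n:=\dim M\geq3$ and $b\geq1$. We first choose the curves that are to become lines, then functions that are to calibrate them, and only then the metric.

Let $e_1,\dots,e_b$ be a basis of~$\Lambda$. We use the index set $I:=\{\pm1,\dots,\pm b\}$ and put $e_{-i}:=-e_i$.

\subsection{Cores and bridges}

Choose disjoint embedded circles in $M$ that represent $e_1,\dots,e_b$, and disjoint tubular neighbourhoods. Each normal bundle has rank at least~$2$, so it splits off a trivial line bundle. Thus a lift of the $i$-th neighbourhood has coordinates $(s,v,w)\in\R\times\R\times\R^{n-2}$ in which $e_i$ acts by $(s,v,w)\mapsto(s+1,v,R_iw)$ with $R_i$ orthogonal. In these coordinates we define the \emph{core} $c_i(t):=(t,0,0)$, the \emph{tube} $T_i:=\{v^2+|w|^2\leq1\}$, and
\[ h:=(1+v^2+|w|^2)\cdot(ds^2+dv^2+|dw|^2),\qquad\tau_i:=s-\tfrac12\,v\,|v|. \]
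We also put $c_{-i}(t):=c_i(-t)$, $T_{-i}:=T_i$, and $\tau_{-i}:=-\tau_i$.

For $i\in I$, the function $\tau_i$ is $C^1$, and $|d\tau_i|_h\leq1$ with equality exactly on $\{w=0\}$. There its gradient is
\[ \grad_h\tau_i=\sign(i)\cdot\frac{\partial_s-|v|\,\partial_v}{1+v^2}. \]
The integral curves in $\{w=0\}$ are the core and two families of smooth \emph{spirals}. The \emph{incoming} ones, with $\sign(i)\cdot v>0$, enter $T_i$ and converge to $c_i$ in the future. The \emph{outgoing} ones, with $\sign(i)\cdot v<0$, converge to $c_i$ in the past and leave~$T_i$.

Let $i,k\in I$ and $z\in\Lambda$. A \emph{bridge} from $c_i$ to $c_k+z$ is a smooth regular curve $\alpha\colon\R\to X$, together with times $t_0<0$ and $t_1>1$, such that:
\begin{itemize}
\item On a neighbourhood of $(-\infty,t_0]$, the curve $\alpha$ is an outgoing spiral for $\tau_i$ with $\tau_i(\alpha(t))=t$. It leaves $T_i$ at time~$t_0$.
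\item On a neighbourhood of $[t_1,\infty)$, the curve $\alpha-z$ is an incoming spiral for $\tau_k$ with $\tau_k(\alpha(t)-z)=t-1$. It enters $T_k$ at time~$t_1$.
\item On $(t_0,t_1)$, the curve $\alpha$ avoids all translates of the tubes.
\end{itemize}
The \emph{reverse} $t\mapsto\alpha(1-t)-z$ is then a bridge from $c_{-k}$ to $c_{-i}-z$.

For all $i,j\in I$ with $j\neq\pm i$ we choose
\[ \text{a bridge }\alpha_{i,j}\text{ from }c_i\text{ to }c_j\quad\text{and}\quad\text{a bridge }\beta_{i,j}\text{ from }c_i\text{ to }c_i+e_j, \]
such that $\alpha_{-j,-i}$ and $\beta_{-i,-j}$ are the reverses of $\alpha_{i,j}$ and $\beta_{i,j}$. Up to reversal, these are $4b(b-1)$ bridges. We require their projections to $M$ to be injective and pairwise disjoint. This can be achieved. For generic times $t_0$ and $t_1$, the projected spirals are distinct and hence disjoint. The complement in $X$ of the translates of the tubes is connected, so the middle parts exist. As $n\geq3$, general position makes their projections embedded and disjoint.

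From now on, ``bridge'' means one of these chosen bridges.

\subsection{The calibrations}

For each bridge $\alpha$, up to reversal, choose an open neighbourhood $W_\alpha$ of $\alpha([t_0,t_1])$ and a smooth function $\theta\colon W_\alpha\to\R$ with $\theta(\alpha(t))=t$. We arrange that $\theta=\tau_i$ near $\alpha(t_0)$ and $\theta=\tau_k(\,\cdot-z)+1$ near $\alpha(t_1)$. We take the sets $W_\alpha$ so thin that they project injectively and disjointly to~$M$, that they meet the translates of cores and bridges only in an arc of~$\alpha$, and that they meet the translates of tubes only where the two formulas for $\theta$ hold.

Let $\eps\in\{\pm1\}^b$ and $\varphi\in\{0,1\}^b$. We put $\eps_{-i}:=-\eps_i$ and $\varphi_{-i}:=\varphi_i$, and we define $\omega_\eps\in H^*$ by $\omega_\eps(e_i)=\eps_i$. We construct a $C^1$-function $u=u_{\eps,\varphi}$ on $X$ with $u(p+z)=u(p)+\omega_\eps(z)$ for all $z\in\Lambda$, and with
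\[ u=\eps_i\tau_i+\varphi_i\ \text{ near }T_i,\qquad u=\chi\circ\theta\ \text{ on }W_\alpha, \]
where $\chi\colon\R\to\R$ is smooth, depends on~$\alpha$, and satisfies $|\chi'|\leq1$.

For a bridge from $c_i$ to $c_k+z$, these prescriptions are compatible if $\chi$ agrees with
\[ \chi_0(t):=\eps_it+\varphi_i\qquad\text{and}\qquad\chi_1(t):=\eps_k(t-1)+\omega_\eps(z)+\varphi_k \]
on neighbourhoods of $(-\infty,t_0]$ and $[t_1,\infty)$, respectively. Let $\mu:=\omega_\eps(z)+\varphi_k-\varphi_i$. This number is $\varphi_j-\varphi_i$ for $\alpha_{i,j}$ and $\eps_j$ for $\beta_{i,j}$, so $|\mu|\leq1$. There are two cases.
\begin{itemize}
\item If $\eps_i=\eps_k$, then $\eps_i(\chi_0-\chi_1)$ is the constant $1-\eps_i\mu\in[0,2]$. As $t_1-t_0>1$, we can interpolate with $|\chi'|\leq1$. If the constant is zero, we take $\chi=\chi_0$.
\item If $\eps_i=-\eps_k$, then the graphs of $\chi_0$ and $\chi_1$ cross at $t=(1+\eps_i\mu)/2\in[0,1]$. We round off the corner.
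\end{itemize}
After shrinking the $W_\alpha$, we extend the periodic function $u-\omega_\eps\circ J$ to all of $M$ by a partition of unity. Let $\cU$ be the finite family of the resulting functions~$u_{\eps,\varphi}$.

\subsection{The metric}

\begin{lemma}\label{lem:metric}
There is a smooth metric $g$ on $M$ with the following properties:
\begin{enumerate}
\item\label{met:1} Every $u\in\cU$ is a calibration.
\item\label{met:2} The function $u_{\eps,\varphi}$ calibrates $c_i$ if $\eps_i=1$. It calibrates $\alpha_{i,j}$ if $\eps_i=\eps_j=1$ and $\varphi_j-\varphi_i=1$. It calibrates $\beta_{i,j}$ if $\eps_i=\eps_j=1$. In particular, all cores and bridges are lines.
\item\label{met:3} Every line calibrated by some $u\in\cU$ is equivalent to a core or a bridge.
\end{enumerate}
\end{lemma}

\begin{proof}
We cover $M$ by open sets of three kinds and choose a metric on each.
\begin{itemize}
\item On the image of the interior of a tube we take~$h$.
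\item On the image of $W_\alpha$ we take a metric with $\grad\theta=\dot\alpha$ along $\alpha$ and $|d\theta|<1$ at all other points. To obtain it, first make $\dot\alpha$ a unit vector orthogonal to $\ker d\theta$. Then rescale conformally so that $|d\theta|=1$ everywhere. Finally, multiply by a function that is $1$ on $\alpha$ and larger elsewhere.
\item The images of the cores and bridges form a closed set. On its complement we take a metric so large that $|du|<1$ for all $u\in\cU$.
\end{itemize}
Let $(\psi_\nu)$ be a subordinate partition of unity and let $h_\nu$ be the local metrics. We define $g$ by patching the dual metrics: $g^{-1}:=\sum_\nu\psi_\nu h_\nu^{-1}$. Then
\[ |du|_g^2=\sum_\nu\psi_\nu\,|du|_{h_\nu}^2\qquad\text{and}\qquad\grad_gu=\sum_\nu\psi_\nu\grad_{h_\nu}u. \]

Ad~\ref{met:1}: Each local metric satisfies $|du|_{h_\nu}\leq1$.

Ad~\ref{met:2}: Let $c$ be one of the listed curves. For a bridge, the conditions say that $\eps_i=\eps_k=\mu=1$, and then $u(c(t))-t$ is constant. The same is true for a core. Along $c$, only local metrics of the first two kinds have positive weight, and each of them gives the gradient~$\dot c$. So $\grad_gu=\dot c$ and $|\dot c|_g^2=du(\dot c)=1$.

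Ad~\ref{met:3}: Let $u$ calibrate the line~$\gamma$. Then $\dot\gamma=\grad_gu$ and $|du|_g=1$ along~$\gamma$. Hence $|du|_{h_\nu}=1$ for every local metric with positive weight at a point of~$\gamma$. This excludes the third kind.

Suppose that the weight of some $W_\alpha$ is positive at a point of~$\gamma$. Up to translation, this point lies on~$\alpha$, we have $\chi'=\pm1$ there, and $\dot\gamma=\pm\dot\alpha$. As both curves are geodesics, $\gamma$ is equivalent to $\alpha$ or to its reverse.

Otherwise, $\gamma$ stays in one translate of a tube $T_i$. It is then an integral curve of $\pm\grad_h\tau_i$ in $\{w=0\}$. No spiral stays in the tube for all times, so $\gamma$ is equivalent to a core.
\end{proof}

We equip $M$ with this metric. The cores give $\|e_i\|\leq1$ and the calibrations give $\omega_\eps\in B^*$. Thus the stable norm is the $\ell^1$-norm of the basis $e_1,\dots,e_b$.

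\subsection{There are no other lines}

\begin{lemma}\label{lem:chain}
Let $i,j\in I$ with $j\neq-i$ and let $z\in\Lambda$. Then there is a $u=u_{\eps,\varphi}\in\cU$ with $\eps_i=\eps_j=1$ and $\Delta_u(c_i,c_j+z)=0$.
\end{lemma}

\begin{proof}
Choose $\eps$ with $\eps_i=\eps_j=1$ whose remaining signs are those of the coordinates of~$z$; the sign of a zero coordinate is arbitrary. Then
\[ z\in e_{l_1}+\dots+e_{l_m}+\Z e_i+\Z e_j \]
with indices $l_\nu\notin\{\pm i,\pm j\}$ that satisfy $\eps_{l_\nu}=1$. If $j\neq i$, choose $\varphi_j=1$ and $\varphi_i=0$. By Lemma~\ref{lem:metric}, $u$ calibrates all $\beta_{i,l_\nu}$, and also $\alpha_{i,j}$ if $j\neq i$.

A bridge converges to its two cores. So if it is calibrated, the barrier between them is zero. Let $z'\in e_{l_1}+\dots+e_{l_m}+\Z e_i$ be such that $z-z'\in\Z e_j$. Lemma~\ref{lem:barrier}~\ref{bar:triangle} gives $\Delta_u(c_i,c_i+z')=0$. Moreover, $\Delta_u(c_i+z',c_j+z')=0$, and $c_j+z'$ is the axis $c_j+z$. One more application of Lemma~\ref{lem:barrier}~\ref{bar:triangle} proves the claim.
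\end{proof}

\begin{proposition}\label{prop:all}
Every line $\gamma$ is calibrated by some $u\in\cU$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:burago}, for each $k\in\N$ there is an $\eps$ with
\[ \omega_\eps\bigl(J(\gamma(k))-J(\gamma(-k))\bigr)\geq2k-C_0. \]
One $\eps$ occurs infinitely often. By~\eqref{eq:defect}, $\gamma$ has finite defect for some function in~$\cU$. Its limits are therefore equivalent to cores or bridges (Lemma~\ref{lem:metric}~\ref{met:3}). As bridges converge to cores, some $c_i$ is a backward limit and some $c_j$ is a forward limit of~$\gamma$.

We claim that for all $s<t$ and $N\in\N$,
\begin{equation}\label{eq:paste}
d\bigl(\gamma(s)-Ne_i,\gamma(t)+Ne_j\bigr)\geq t-s+2N.
\end{equation}
Indeed, given $\rho>0$, there are $s'<s$ and $t'>t$ with
\[ d\bigl(\gamma(s'-N),\gamma(s')-Ne_i\bigr)<\rho\quad\text{and}\quad d\bigl(\gamma(t'+N),\gamma(t')+Ne_j\bigr)<\rho. \]
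We apply the triangle inequality to $d(\gamma(s'-N),\gamma(t'+N))=t'-s'+2N$ and get
\[ t'-s'+2N\leq2\rho+(s-s')+d\bigl(\gamma(s)-Ne_i,\gamma(t)+Ne_j\bigr)+(t'-t). \]
This proves~\eqref{eq:paste}. In particular $j\neq-i$, as otherwise the left-hand side of~\eqref{eq:paste} would be $t-s$.

For $\nu\in\N$, choose $s_\nu<-\nu$ and $t_\nu>\nu$ such that $\gamma(s_\nu)$ is within distance $1/\nu$ of a point $p$ on a translate of~$c_i$, and $\gamma(t_\nu)$ is within distance $1/\nu$ of a point $q$ on a translate of~$c_j$. Lemma~\ref{lem:chain} provides a $u_\nu\in\cU$ that calibrates these two axes and has zero barrier between them. By Lemma~\ref{lem:barrier}~\ref{bar:limit},
\[ \lim_{N\to\infty}\bigl(d(p-Ne_i,q+Ne_j)-2N\bigr)=u_\nu(q)-u_\nu(p). \]
Together with~\eqref{eq:paste}, this gives
\[ t_\nu-s_\nu\leq u_\nu(q)-u_\nu(p)+\frac2\nu\leq u_\nu(\gamma(t_\nu))-u_\nu(\gamma(s_\nu))+\frac4\nu. \]
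Thus $D_{u_\nu}(\gamma|_{[-\nu,\nu]})\leq4/\nu$. As $\cU$ is finite, one function occurs infinitely often among the $u_\nu$, and it calibrates~$\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~\ref{main:sharp}]
By Lemma~\ref{lem:metric} and Proposition~\ref{prop:all}, the $\R$-homologically minimal geodesics of $g$ are exactly the projections of the cores and bridges. Up to reversal, these have pairwise disjoint images, and their number is $b+4b(b-1)=4b^2-3b$.
\end{proof}

\subsection{Comparison to earlier results}

Prescribing the stable norm by short curves in thin tubes goes back to Hedlund~\cite{hedlund} and Bangert~\cite{bangert}; for general manifolds see~\cite{ammann,BB,jotz}. On $T^3$, our metric has $15$ homoclinic minimal geodesics, including the three closed ones, and $12$ heteroclinic ones. This is the configuration that Ammann and L\"oh expected to be realisable \cite[Section~1.4]{AL}. Theorem~\ref{thm:main} shows that no metric has fewer minimal geodesics.

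Bolotin and Rabinowitz~\cite{BR} found minimal geodesics on $T^n$ that are asymptotic to closed minimal geodesics of a fixed class, under additional hypotheses on the metric. With these results, Ammann and L\"oh obtained $21$ minimal geodesics for certain Hedlund metrics on $T^3$ \cite[Section~9.5]{AL}. Proposition~\ref{prop:vertex} needs no hypothesis other than the finiteness of~$\cN$.

Finally, if $B$ is a $2k$-gon, then~\eqref{eq:count} gives $\cN\geq5k$. The total of $3k$ stated in \cite[Example~9.5]{AL} leaves out the geodesics with sideways steps, which are listed for $k=2$ in \cite[Example~9.4]{AL}.

\end{document}
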